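\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Lyapunov exponents for the skew-shift]{Positivity of Lyapunov exponents for the skew-shift at every coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

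\begin{abstract}
We study discrete Schr\"odinger operators with potential $f(x+ny+\binom n2\alpha)$, and their analogues over skew-shifts of higher dimension. For every irrational $\alpha$ and every non-constant $f\in C^2$, the Lyapunov exponent is shown to be positive at almost every energy. In particular, the skew-shift with cosine potential has no absolutely continuous spectrum at any non-zero coupling. The proof combines Kotani theory, a subharmonicity bound for block Toeplitz determinants, and a multiscale analysis that needs no initial scale estimate.
\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be an invertible ergodic transformation of a probability space $\Omega$, and let $V_\omega(n)$ be obtained by sampling a bounded function along the orbit of $\omega$. The associated Schr\"odinger operator on $\ell^2(\Z)$ is
\be
 (H_\omega u)(n)=u(n+1)+u(n-1)+V_\omega(n)u(n).
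\ee
Its Lyapunov exponent $L(E)$ is the typical growth rate of solutions of $H_\omega u=Eu$. By the Ishii--Pastur--Kotani theorem, the almost sure absolutely continuous spectrum is empty exactly if
\be
 \cZ=\{E\in\R:\ L(E)=0\}
\ee
has Lebesgue measure zero. This is the case for independent random potentials of any strength. It fails for weak analytic quasi-periodic potentials with Diophantine frequency.

The skew-shift has zero entropy, but its potentials are expected to behave like random ones. Proving positivity of its Lyapunov exponent at small coupling is a problem posed by Schlag \cite{schl}; see also \cite[Chapter~15]{bbook} and \cite{dam}. It was the motivation for Kr\"uger's paper \cite{kr}, and the conjectures for this model are described as open in the recent work \cite{ds}. We solve this problem for almost every energy, with no restriction on the coupling or on the irrational frequency.

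\section{The skew-shift}

We first recall what is known and then state the new result. Let $K\geq2$, $\Omega=\T^K$ with $\T=\R/\Z$, and let $\alpha$ be irrational. The skew-shift
\be
 (T\omega)_1=\omega_1+\alpha,\qquad (T\omega)_i=\omega_i+\omega_{i-1}\quad(2\leq i\leq K)
\ee
is minimal and ergodic for Lebesgue measure. Write $x=\omega_K$, $y=\omega_{K-1}$ and $x_n=(T^n\omega)_K$. Given $f:\T\to\R$, put
\be
 V_\omega(n)=f(x_n).
\ee
The standard example is $K=2$, where $x_n=x+ny+\binom n2\alpha$, and $f(x)=2\lambda\cos(2\pi x)$. There Herman's method \cite{her} gives $L(E)\geq\log\lambda$, which settles $\lambda>1$. Large analytic potentials were treated by Bourgain, Goldstein, and Schlag \cite{bgs}. For weak potentials, the closest earlier results are the following two.

\begin{theorem}[Bourgain \cite{b1,b2}]
 In the standard example, for small $\lambda$ there is a set of $\alpha$ of positive measure, depending on $\lambda$, along which $|\cZ|\to0$ as $\lambda\to0$.
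\end{theorem}

\begin{theorem}[Kr\"uger \cite{kr}]
 Let $f=\lambda f_0$, with $f_0$ bounded, non-constant and of mean zero, and let $\delta>0$. If $K$ is large and $\lambda_1(K)\leq\lambda\leq\lambda_2$, then $L(E)\geq\kappa\lambda^2$ for $\delta\leq|E|\leq2-\delta$ outside a set of small measure. Here $\kappa>0$, and $\lambda_1(K)\to0$ as $K\to\infty$.
\end{theorem}

Han, Lemm, and Schlag \cite{hls1,hls2} gave an effective finite size criterion and analyzed the lowest orders in $\lambda$. Positivity at all couplings is known for some related models in which the phase $x$ acts as a spectral parameter. These are skew-shift CMV matrices \cite{kr2,cw} and the unbounded tangent potential \cite{sw}. Bounded potentials do not have this symmetry. We will prove

\begin{theorem}\label{thm:main}
 Let $K\geq2$, let $\alpha$ be irrational, and let $f\in C^2(\T,\R)$ be non-constant. Then $L(E)>0$ for Lebesgue almost every $E\in\R$.
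\end{theorem}

\begin{corollary}
 Under these assumptions, $H_\omega$ has no absolutely continuous spectrum for any $\omega$. For almost every $\omega$ and almost every $\beta\in\R$, its restriction to $n\geq1$ with boundary condition $u(0)=\beta u(1)$ has pure point spectrum with exponentially decaying eigenfunctions.
\end{corollary}

\begin{proof}
 The absolutely continuous spectrum is almost surely empty, and by minimality it does not depend on $\omega$ \cite{ls}. By the theorems of Oseledets and Fubini, for almost every $\omega$ the following holds outside a null set of energies: each solution grows or decays exponentially at $+\infty$. By spectral averaging \cite{siwo}, that null set has spectral measure zero for almost every $\beta$. The spectral measure is carried by energies with a polynomially bounded solution obeying the boundary condition. These solutions must therefore decay exponentially.
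\end{proof}

The proof of Theorem~\ref{thm:main} is by contradiction and gives no lower bound for $L(E)$. We do not prove positivity at every single energy, nor localization on the whole line.

\section{Statement of the intermediate results}\label{sec:results}

We write $e(t)=e^{2\pi it}$ and $\|\cdot\|_p$ for the norm of $L^p(\Omega)$. For $v\in\R^2$, the point $\omega+v$ is obtained by adding $v$ to $(x,y)$. Then
\be\label{eq:shear}
 T^n(\omega+(s,t))=T^n\omega+(s+nt,t).
\ee
The transfer matrices are
\be
 A_n(z,\omega)=\begin{pmatrix}z-f(x_n)&-1\\1&0\end{pmatrix}\cdots\begin{pmatrix}z-f(x_1)&-1\\1&0\end{pmatrix},
\ee
and $L(E)=\lim\frac1n\int\log\|A_n(E,\omega)\|\,d\omega$. For real $E$, introduce
\be
 Q_n=\sum_{j=1}^nA_j^{\top}e_2e_2^{\top}A_j,\qquad \rho_n=\sqrt{\det Q_n},
\ee
where $e_1,e_2$ is the standard basis. We have
\be\label{eq:Qadd}
 Q_{n+n'}=Q_n+A_n^{\top}(Q_{n'}\circ T^n)A_n.
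\ee
Since $\rho_2=1$, Minkowski's determinant inequality gives $\rho_n\geq n/3$ for $n\geq2$.

The first ingredient says that on $\cZ$ the transfer matrices are almost rotations, in a suitable basis at each scale. It is essential that this holds uniformly in $\omega$.

\begin{proposition}\label{prop:kotani}
 For almost every $E\in\cZ$ the following hold.
 \begin{enumerate}
 \item There is $\Lambda\geq1$ such that $\rho_n(\omega)\leq\Lambda n$ for all $n$ and $\omega$.
 \item If $B_n:\Omega\to\SL(2,\R)$ satisfy $B_n^\top Q_nB_n=\rho_nI$, then
 \[
  \lim_{n\to\infty}\sup_\omega\|B_n(T^n\omega)^{-1}A_n(E,\omega)B_n(\omega)\|=1 .
 \]
 \end{enumerate}
\end{proposition}

The second ingredient concerns loops $A\in C^2(\T,\SL(2,\R))$, acting by multiplication on $L^2(\T,\C^2)$. For $I\subseteq\Z$, let $P_I$ be the projection onto the Fourier modes in $I$, and let $\mathcal T(A)$ be the compression of $A$ to the modes $\geq0$. By the Szeg\H o--Widom theorem \cite{wid},
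\be\label{eq:widom}
 W(A):=\lim_{J\to\infty}\det\big(P_{[-J,J]}AP_{[-J,J]}\big)=\det\big(\mathcal T(A)\mathcal T(A^{-1})\big).
\ee
The last operator differs from the identity by a product of two Hilbert--Schmidt Hankel operators. Hence $W$ is continuous in the $C^2$ topology.

\begin{proposition}\label{prop:herman}
 Let $E\in\R$, $N\geq1$, and $v=(1,0)$ or $v=(0,1)$. Then
 \[
  \int_\Omega\log\big|W\big(t\mapsto A_N(E,\omega+tv)\big)\big|\,d\omega\geq0 .
 \]
\end{proposition}

Roughly, oscillation of a loop in the direction of rotations decreases $W$, and oscillation in the symmetric directions increases it. So Proposition~\ref{prop:herman} bounds the first kind of oscillation by the second. The multiscale analysis shows that both must be small on $\cZ$.

To state this, let $r_0=i$ and $r_n=z-f(x_n)-1/r_{n-1}$. For $\im z\geq0$ we have $\im r_n>0$. The product
\be\label{eq:defp}
 p_N(z,\omega)=r_1\cdots r_N=(A_N)_{11}-i(A_N)_{12}
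\ee
is a monic polynomial in $z$, and we put $\log p_N=\sum\log r_n$. Fix $k_0\neq0$ with $\hat f(k_0)\neq0$, and introduce
\be
 \Phi_N(z,\omega)=\int_0^1\log p_N(z,\omega+(t,0))\,e(-k_0t)\,dt .
\ee

\begin{proposition}\label{prop:phase}
 For each $\Lambda\geq1$ there is an integer $M\geq2$ with the following property. If $E$ satisfies (1), with this $\Lambda$, and (2) of Proposition~\ref{prop:kotani}, then $\|\Phi_N(E,\cdot)\|_1\leq C(E)N^{1/8}$ for all $N=M^j$.
\end{proposition}

For large $z$, the function $\Phi_N$ is to leading order a Weyl sum of size $\sqrt N$. Since $\Phi_N$ is analytic in $z$, this will contradict $|\cZ|>0$.

Several ideas come from earlier work. Proposition~\ref{prop:kotani} is related to the almost sure results of Avila, Last, and Simon \cite{als}. Its proof uses the reflectionless property in the spirit of Remling \cite{rem}, and a Bernstein--Walsh argument as in M\'at\'e, Nevai, and Totik \cite{mnt}. Proposition~\ref{prop:herman} applies Herman's idea to the determinants familiar from loop groups \cite{ps}. Renormalizing a cocycle at Kotani energies goes back to Avila and Krikorian \cite{ak}. Lemma~\ref{lem:birk} is a form of mixing by shearing, and Lemma~\ref{lem:S}(3) is a fractional Leibniz rule of the type in \cite{kpv}.

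Sections~\ref{sec:kotani} and \ref{sec:toeplitz} prove Propositions~\ref{prop:kotani} and \ref{prop:herman}. Section~\ref{sec:norms} collects estimates for functions on $\Omega$. Sections~\ref{sec:step} and \ref{sec:induction} prove Proposition~\ref{prop:phase}, and Section~\ref{sec:proof} proves Theorem~\ref{thm:main}. The potential theory we use can be found in \cite{ran}.

\section{Kotani theory: Proof of Proposition~\ref{prop:kotani}}\label{sec:kotani}

For $z$ in the upper half-plane $\C_+$, let $\psi_\pm$ be the solutions that are square summable at $\pm\infty$. Put $m=\psi_-(1)/\psi_-(0)$ and $\tilde m=\psi_+(1)/\psi_+(0)$. These functions are analytic in $z$ and continuous in $\omega$, and $\im m>0>\im\tilde m$. Kotani's theorem \cite{kot,sim} states that for almost every $\omega$,
\be\label{eq:refl}
 \tilde m(t+i0,\omega)=\overline{m(t+i0,\omega)}\notin\R\quad\text{for almost every }t\in\cZ .
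\ee
Let $d$ be the hyperbolic distance on $\C_+$, and let $h(z)$ be the harmonic measure of $\R\setminus\cZ$ seen from $z$. Then $h(t+i\eta)\to0$ as $\eta\to0$ for almost every $t\in\cZ$.

\begin{lemma}\label{lem:slow}
 There is an absolute constant $C$ such that, if $h(t+i\eta)\leq1/C$, then for all $\omega$
 \[
  d\big(m(t+i\eta,\omega),m(t+2i\eta,\omega)\big)\leq C\,h(t+i\eta).
 \]
\end{lemma}

\begin{proof}
 By continuity we may assume \eqref{eq:refl}. For a M\"obius map $\gamma\in\SL(2,\R)$, the function $F=\gamma m-\gamma\tilde m$ maps $\C_+$ to itself and has argument $\pi/2$ on $\cZ$. The Poisson formula for $\arg F$ gives
 \be\label{eq:poisson}
  |\arg F(z)-\tfrac\pi2|\leq\tfrac\pi2h(z),\qquad |(\log F)'(z)|\leq\tfrac\pi2\,h(z)/\im z .
 \ee
 Given $z$, choose $\gamma$ moving $m(z)$ and $\overline{\tilde m(z)}$ to $a+i$ and $-a+i$. Then $F(z)=2a+2i$, so $d(m,\overline{\tilde m})=O(h)$. Consequently $|F|=2\im(\gamma m)(1+O(h))$ for every $\gamma$. By the second bound in \eqref{eq:poisson} and Harnack's inequality, $\log\im(\gamma m)$ changes by $O(h(t+i\eta))$ between $t+i\eta$ and $t+2i\eta$. Now choose $\gamma$ moving these two values of $m$ to the imaginary axis.
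\end{proof}

For $z=t+i\eta$, write $m_j=m(z,T^j\omega)$, so that $m_j=z-f(x_j)-1/m_{j-1}$. Introduce
\[
 U_j(z)=\frac1{\sqrt{\im m_j}}\begin{pmatrix}\im m_j&\re m_j\\0&1\end{pmatrix},\qquad
 v_j(z)=U_j\begin{pmatrix}i\\1\end{pmatrix},\qquad q_n(z)=\sum_{j=1}^n\frac{\eta}{\im m_j}.
\]
The $j$th factor of $A_n(z)$ maps $v_{j-1}$ to a multiple of $v_j$ of modulus $(1-\eta/\im m_j)^{-1/2}$. The $j$th factor of $A_n(t)$ maps $m_{j-1}$ to $m_j-i\eta$, so in the bases $U_{j-1},U_j$ its norm is this same number. Therefore
\be\label{eq:flux}
 \|U_n^{-1}A_n(z)U_0\|\geq e^{q_n/2},\qquad
 \max_{j\leq n}\|U_j^{-1}A_j(t)U_0\|\leq e^{q_n}\ \text{ if }q_n\leq\tfrac12 .
\ee

\begin{lemma}\label{lem:q}
 For almost every $E\in\cZ$, we have $\sup_{n,\omega}q_n(E+i/n)<\infty$.
\end{lemma}

\begin{proof}
 By Egorov's theorem it suffices to treat a compact $\cZ'\subseteq\cZ$ of positive measure on which $h(t+i\eta)\to0$ uniformly. Let $g(z,\zeta)$ be the Green's function of the complement of $\cZ'$.

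 Almost every $E\in\cZ'$ is a density point of $\cZ'$ at which $g(\cdot,\infty)$ vanishes and the maximal function of the equilibrium measure is finite. Fix such an $E$, let $n$ be large, and put $z_0=E+i/n$. Then
 \be\label{eq:green}
  n\,g(z_0,\infty)\leq C,\qquad g(z_0,\bar z_0)\leq C .
 \ee
 The first bound comes from the maximal function. The second holds because the rescaled set $n(\cZ'-E)\cap[-1,1]$ has measure at least $1$, hence capacity at least $1/4$.

 Fix $\omega$ and put $q=q_n(z_0)$. For $t\in\cZ'$, let $w=n|t-\bar z_0|\geq1$, so that $e^{d(z_0,t+i/n)}\leq4w^2$. The Schwarz--Pick lemma gives $q_n(t+i/n)\leq4w^2q$. Iterating Lemma~\ref{lem:slow}, we get
 \[
  q_n(t+i\eta)\leq C(n\eta)^{1/2}w^2q\qquad(\eta\leq1/n).
 \]
 This is at most $1/2$ for $n\eta=c(1+q)^{-2}w^{-4}$ with $c$ small. Apply \eqref{eq:flux} at this point and change bases, using $\|U_j(z)^{-1}U_j(z')\|\leq e^{d(z,z')/2}$. We find that the matrix polynomial $G(z)=U_n(z_0)^{-1}A_n(z)U_0(z_0)$ satisfies
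 \[
  \|G(t)\|\leq C(1+q)^2w^6\qquad(t\in\cZ').
 \]
 The function
 \[
  \log\|G(z)\|-6\log|n(z-\bar z_0)|-6g(z,\bar z_0)-n\,g(z,\infty)
 \]
 is subharmonic and bounded above off $\cZ'$. By the maximum principle it is at most $C+2\log(1+q)$. At $z=z_0$, \eqref{eq:flux} and \eqref{eq:green} give $q/2\leq C+2\log(1+q)$. So $q$ is bounded.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:kotani}]
 Let $E$ satisfy Lemma~\ref{lem:q} and $h(E+i\eta)\to0$. Fix a small $\eps>0$, and put $z=E+i\eps/n$, $z'=E+2i\eps/n$, $U_j=U_j(z)$. All error terms below are uniform in $\omega$. The symbol $o(\cdot)$ refers to $n\to\infty$, and $C$ and $O(\cdot)$ do not depend on $\eps$.

 Lemmas~\ref{lem:slow} and \ref{lem:q} give $\sum_{j\leq n}1/\im m_j\leq Cn$ for large $n$, that is, $q_n(z)\leq C\eps$. By \eqref{eq:flux}, the matrices $\hat A_j=U_j^{-1}A_j(E)U_0$ have norm $1+O(\eps)$. Thus
 \[
  \hat Q=U_0^\top Q_nU_0=\sum_{j=1}^n\frac{\hat A_j^\top e_2e_2^\top\hat A_j}{\im m_j}
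 \]
 has trace at most $Cn$. This proves (1).

 In the bases $U_j$, replacing $E$ by $z$ or $z'$ multiplies the $j$th factor by $I+O(\eps/(n\im m_j))$. So it changes each $\hat A_j$ by $O(\eps)$. Let $\psi_j=e_2^\top A_j(z)v_0(z)$ and $\psi'_j=e_2^\top A_j(z')v_0(z')$. Since $U_0^{-1}U_0(z')=I+o(1)$, we obtain
 \[
  \sum_{j=1}^n\psi_j\psi_j'=(i,1)\,\hat Q\,(i,1)^\top+O(\eps n)+o(n).
 \]
 On the other hand, $(z-z')\sum\psi_j\psi'_j$ is the difference of the Wronskians at $n$ and at $0$. These are bounded multiples of $\det(v_j(z),v_j(z'))$ for $j=n,0$, which are $o(1)$ by Lemma~\ref{lem:slow}. So $|(i,1)\hat Q(i,1)^\top|=O(\eps n)+o(n)$.

 This number is the difference of the eigenvalues of $\hat Q$. As $\rho_n\geq n/3$, we get $\hat Q=\rho_n(I+O(\eps)+o(1))$. Hence $U_0^{-1}B_n(\omega)$ is within $O(\eps)+o(1)$ of a rotation, and so is $U_n^{-1}B_n(T^n\omega)$. Since $\|\hat A_n\|=1+O(\eps)$ and $\eps$ is arbitrary, (2) follows.
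\end{proof}

\section{Block Toeplitz determinants}\label{sec:toeplitz}

\begin{proof}[Proof of Proposition~\ref{prop:herman}]
 By continuity of $W$ and Fatou's lemma, we may assume that $f$ is a trigonometric polynomial. The loop is then $A=a_N\cdots a_1$, where each
 \[
  a_n(t)=\begin{pmatrix}E-f_n(t)&-1\\1&0\end{pmatrix}
 \]
 acts as a band matrix on the Fourier modes. Here $f_n(t)=f(x_n+t)$ or $f_n(t)=f(x_n+nt)$, according to the choice of $v$. For a finite interval $I$, let $a_n^I=P_Ia_nP_I$ and $A^I=a_N^I\cdots a_1^I$. Each $a_n^I$ has determinant $1$ and a banded inverse.

 Take $I=[-J,J]$ and $I'=[-2J,J]$ with $J$ large. Expanding the products over paths in the modes, we find
 \[
  P_IAP_I=A^I+D_-+D_+,\qquad P_IA^{I'}P_I=A^I+D_- .
 \]
 Here $D_\pm$ collects the paths that leave $I$ at $\pm J$, and it is supported within a distance of $\pm J$ that does not depend on $J$. So $\det(P_IAP_I)=F_-F_+$, where $F_\pm=\det(1+D_\pm(A^I)^{-1})$. Complex conjugation commutes with the $a_n$ and reflects the modes, so $F_+=\overline{F_-}$. Thus
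 \be\label{eq:Fsq}
  \det(P_IAP_I)=|F_-|^2,\qquad F_-=\det(P_IA^{I'}P_I).
 \ee

 Now translate $\omega$ by $(0,s)$ if $v=(1,0)$, and by $(s,0)$ if $v=(0,1)$. This replaces $a_n(t)$ by $a_n(t+s\beta_n)$, with $\beta_n=n$ or $\beta_n=1/n$ respectively. In both cases $\beta_n$ is strictly monotone.

 Expand $F_-$ by the Cauchy--Binet formula. The terms are indexed by sets $S_0,\dots,S_N\subseteq I'\times\{1,2\}$ of equal size, with $S_0=S_N=I\times\{1,2\}$. Let $\mu(S)$ be the sum of the modes occurring in $S$. A term depends on $s$ through the factor
 \[
  e\Big(s\sum_{n=1}^{N-1}(\beta_{n+1}-\beta_n)\big(\mu(S_0)-\mu(S_n)\big)\Big).
 \]
 Since $I$ consists of the largest modes in $I'$, we have $\mu(S_0)>\mu(S_n)$ unless $S_n=S_0$. So $F_-$ is a polynomial in $e(s/N!)$, or in $e(-s/N!)$, with constant term $\prod\det a_n^I=1$. By Jensen's inequality, the mean of $\log|F_-|$ over $s$ is non-negative. Integrate over $\omega$, use \eqref{eq:Fsq}, and let $J\to\infty$, again by Fatou's lemma.
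\end{proof}

We need a matching upper bound. For a loop $g$, write $[g]^2=\sum_k|k|\,|\hat g(k)|^2$, with the Hilbert--Schmidt norm for matrices. For $|u|=1$, let $R(u)\in\mathrm{SO}(2)$ be the rotation by $\arg u$.

\begin{lemma}\label{lem:upper}
 Let $A=e^{Y_0'}\cdots e^{Y_r'}\,R(u)\,e^{Y_r}\cdots e^{Y_0}$, where all factors are $C^2$ loops and $Y_i,Y_i'$ are real, symmetric and traceless. Assume $\|Y_i\|_\infty,\|Y_i'\|_\infty\leq1/8$ for $i\geq1$. Then
 \[
  \log|W(A)|\leq-\tfrac12[u]^2+C\sum_{i=1}^r4^{r-i}\big([Y_i]^2+[Y'_i]^2\big)+C'4^r\big([Y_0]^2+[Y'_0]^2\big).
 \]
 Here $C$ is absolute, and $C'$ depends only on $\|Y_0\|_\infty$ and $\|Y_0'\|_\infty$.
\end{lemma}

\begin{proof}
 Let $P=P_{[-J,J]}$. For a loop $g$ we have $\|[P,g]\|_{\HS}^2\leq2[g]^2$, with equality in the limit $J\to\infty$.

 Consider a subspace $\mathcal V$ of dimension $\operatorname{rank}P$ and a symmetric traceless loop $Y$. Let $P_t$ be the orthogonal projection onto $e^{tY}\mathcal V$. Put $D_t=\|P_t-P\|_{\HS}$ and $c=\|[P,Y]\|_{\HS}$. Then $\|\dot P_t\|_{\HS}=\|[P_t,Y]\|_{\HS}\leq c+2\|Y\|_\infty D_t$, so
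 \be\label{eq:Dt}
  D_t\leq e^{2\|Y\|_\infty}(D_0+c)\qquad(0\leq t\leq1).
 \ee
 The volume expansion of $e^{tY}$ on $\mathcal V$ has logarithmic derivative $\tr(P_tY)=\tr((P_t-P)Y)$. With respect to $P$, the diagonal blocks of $P_t-P$ agree up to sign with those of $(P_t-P)^2$. Hence
 \be\label{eq:vol}
  |\tr(P_tY)|\leq\|Y\|_\infty D_t^2+cD_t .
 \ee

 Apply $e^{Y_0},\dots,e^{Y_r}$ in turn to $\operatorname{Ran}P$, and let $c_i=\|[P,Y_i]\|_{\HS}$. Define $\gamma_0=C'c_0$ and $\gamma_i=\sqrt2(\gamma_{i-1}+c_i)$. By \eqref{eq:Dt} and \eqref{eq:vol}, the distance $D_t$ is at most $\gamma_i$ during step $i$, and the logarithm of the volume grows by at most $\gamma_i^2$. Note that $\sum\gamma_i^2\leq2\gamma_r^2$. Do the same with the $Y_i'$, giving numbers $\gamma'_i$. Call the two final projections $\Pi$ and $\Pi'$.

 Now $|\det(PAP)|$ is the product of the two volume expansions and of the cosines of the principal angles between $R\operatorname{Ran}\Pi$ and $\operatorname{Ran}\Pi'$, where $R=R(u)$. The product of the cosines is at most $\exp(-\frac14\|R\Pi R^{-1}-\Pi'\|_{\HS}^2)$. Moreover,
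 \[
  \|R\Pi R^{-1}-\Pi'\|_{\HS}^2\geq\tfrac12\|[P,R]\|_{\HS}^2-(\gamma_r+\gamma_r')^2,
 \]
 and $\|[P,R]\|^2_{\HS}\to4[u]^2$ as $J\to\infty$. Finally, $\gamma_r^2\leq C(2^r\gamma_0^2+\sum_{i\geq1}4^{r-i}c_i^2)$ by Cauchy--Schwarz, and likewise for $\gamma_r'$.
\end{proof}

\section{Seminorms adapted to the skew-shift}\label{sec:norms}

Decompose a $C^2$ function on $\Omega$ as $g=\sum g_{k,l}$, where $g_{k,l}(\omega+(s,t))=e(ks+lt)g_{k,l}(\omega)$. By \eqref{eq:shear}, composition with $T^n$ moves the frequency $(k,l)$ to $(k,l+nk)$. For $v\in\R^2$, put
\be\label{eq:half}
 [g]_v^2=\sum_{k,l}|kv_1+lv_2|\,\|g_{k,l}\|_2^2=\frac1{4\pi^2}\int_\R\|g(\cdot+tv)-g\|_2^2\,\frac{dt}{t^2}.
\ee
We write $[g]_x$ and $[g]_y$ for $v=(1,0)$ and $v=(0,1)$. Their squares are the averages over $\omega$ of $[t\mapsto g(\omega+tv)]^2$. At scale $N$ we use
\[
 [g]_N^2=[g]_x^2+N^{-1}[g]_y^2,\qquad \nabla_N=(\partial_x,N^{-1}\partial_y).
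\]
Note that $[g\circ T]_x=[g]_x$ and $[g\circ T^n]_N^2\leq(1+|n|/N)[g]_N^2$.

The integral formula in \eqref{eq:half} shows that a Lipschitz map increases $[\cdot]_v$ by at most its Lipschitz constant. It also gives $[gh]_v\leq\|g\|_\infty[h]_v+\|h\|_\infty[g]_v$, and
\be\label{eq:unimod}
 \big|[\tau g]_v-[g]_v\big|\leq\|g\|_\infty[\tau]_v\qquad\text{if }|\tau|=1 .
\ee

\begin{lemma}\label{lem:birk}
 For $J,N\geq1$ and any functions $g_0,\dots,g_J$,
 \[
  \Big\|\nabla_{JN}\sum_{n=0}^Jg_n\circ T^{nN}\Big\|_2^2\leq17\sum_{n=0}^J\|\nabla_Ng_n\|_2^2 .
 \]
\end{lemma}

\begin{proof}
 The frequency $(k,l)\neq0$ of $g_n\circ T^{nN}$ enters $\|\nabla_Ng_n\|_2^2$ with weight $4\pi^2w_n$, where $w_n=k^2+(l/N-nk)^2$. Also $k^2+(l/JN)^2\leq3k^2+2w_n/J^2$. So
 \[
  \sum_{n=0}^J\frac{k^2+(l/JN)^2}{w_n}\leq3(1+\pi)+4\leq17 .
 \]
 Apply Cauchy--Schwarz at each frequency.
\end{proof}

The frequencies $(1,n)$ of the phases $x_1,\dots,x_N$ lie in the cone $|l|\leq N|k|$. The part of $g$ far outside this cone is measured by
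\be\label{eq:defD}
 D_N(g)=\sum_{k,l}\Big(\frac{|l|}N-32|k|\Big)_+\|g_{k,l}\|_2^2=\frac{[g]_{v_+}^2+[g]_{v_-}^2}2-32[g]_x^2,
\ee
where $v_\pm=(\pm32,1/N)$. Clearly $[g]_N^2\leq33[g]_x^2+D_N(g)$. We will control $D_N$ by an $L^1$ quantity that behaves better under iteration.

Fix even smooth functions $\psi,\chi:\R\to[0,1]$ as follows. The function $\psi$ is supported in $\frac12\leq|l|\leq2$, with $\sum_{\nu\geq0}\psi(2^{-\nu}l)=1$ for $|l|\geq1$. The function $\chi$ is supported in $[-2,2]$ and equals $1$ on $[-1,1]$. Put
\be\label{eq:Pi}
\begin{split}
 \Pi_{\nu,N}g&=\sum_{k,l}\psi(2^{-\nu}l)\chi(2^{4-\nu}Nk)g_{k,l}\\
 &=\int_{\R^2}\kappa(s,t)\,g(\cdot+2^{-\nu}(Ns,t))\,ds\,dt,
\end{split}
\ee
where $\kappa$ is a fixed real Schwartz function of mean zero. Define
\[
 S_N(g)=\frac1N\sum_{\nu\geq0}2^\nu\|\Pi_{\nu,N}g\|_1 .
\]
This is finite for $g\in C^2$.

\begin{lemma}\label{lem:S}
 The following hold with absolute constants $C$.
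 \begin{enumerate}
 \item $D_N(g)\leq2\|g\|_\infty S_N(g)$.
 \item If $M\geq16$ and $0\leq n\leq2M$, then $S_{MN}(g\circ T^{nN})\leq CM^{-1}S_N(g)$.
 \item If $F$ is $C^2$ on a convex set containing the range of $g=(g_1,\dots,g_r)$, then
 \[
  S_N(F(g))\leq\sum_i\|(\partial_iF)(g)\|_\infty S_N(g_i)+C\|F''\|_\infty[g]_N^2 .
 \]
 \end{enumerate}
\end{lemma}

\begin{proof}
 If $|l|\geq32N|k|$, the factor $\chi$ in \eqref{eq:Pi} equals $1$ whenever the factor $\psi$ is non-zero. So the symbol of $\sum2^\nu\Pi_{\nu,N}$ is non-negative, and it is at least $|l|/2$ in this region. Pairing with $g$ gives (1).

 For (2), write $\Pi_{\nu,MN}(g\circ T^{nN})=(\tilde\Pi g)\circ T^{nN}$. The multiplier $\tilde\Pi$ has norm at most $\int|\kappa|$ on $L^1$. On the support of its symbol, $MN|k|\leq2^\nu/8$ and $2^{\nu-1}\leq|l+nNk|\leq2^{\nu+1}$. Hence $2^{\nu-2}\leq|l|\leq2^{\nu+2}$ and $|l|\geq32N|k|$ there. So $\tilde\Pi=\tilde\Pi\sum_{|\nu'-\nu|\leq3}\Pi_{\nu',N}$, and (2) follows by summing over $\nu$.

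 For (3), let $\Delta g=g(\cdot+2^{-\nu}(Ns,t))-g$. Since $\kappa$ has mean zero, Taylor's formula gives
 \[
  |\Pi_{\nu,N}F(g)-F'(g)\Pi_{\nu,N}g|\leq\|F''\|_\infty\int|\kappa|\,|\Delta g|^2\,ds\,dt .
 \]
 The integral has $L^1$ norm at most $C\sum_{k,l}\min\big(1,4^{-\nu}(N|k|+|l|)^2\big)\|g_{k,l}\|_2^2$. Multiplying by $2^\nu/N$ and summing over $\nu$ gives at most $C[g]_N^2$.
\end{proof}

\section{The multiscale step}\label{sec:step}

Fix $\Lambda$ and an energy $E$ as in Proposition~\ref{prop:phase}. We will choose a large integer $M$ depending only on $\Lambda$, then a small $\delta>0$, and then a large $j_0$. We use three kinds of generic constants:
\begin{itemize}
\item $C_0$ depends only on $\Lambda$;
\item $C_M$ depends only on $\Lambda$ and $M$;
\item $C_*$ may depend on everything except the scale index $j$.
\end{itemize}
In particular, we may always assume $C_M\delta^{1/2}\leq1$.

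Let $N_j=M^j$ for $j\geq j_0$. We identify $b\in\C$ with the symmetric traceless matrix $\left(\begin{smallmatrix}\re b&\im b\\\im b&-\re b\end{smallmatrix}\right)$, so that $R(u)^\top bR(u)=\bar u^2b$. From now on $B_j$ denotes a basis at scale $N_j$. Put $B_{j_0}=(Q_{N_{j_0}}/\rho_{N_{j_0}})^{-1/2}$, and define symmetric traceless $Y_j$ and $B_{j+1}$ inductively by
\be
 B_j^\top Q_{N_{j+1}}B_j=\rho_{N_{j+1}}e^{2Y_j},\qquad B_{j+1}=B_je^{-Y_j}.
\ee
Then $B_j^\top Q_{N_j}B_j=\rho_{N_j}I$. Using the polar decomposition, define $C^2$ functions $g_j=(u_j,b_j,\sigma_j)$ by
\be\label{eq:block}
 (B_j\circ T^{N_j})^{-1}A_{N_j}B_j=R(u_j)e^{b_j},\qquad\sigma_j=\log(\rho_{N_j}/N_j).
\ee
By the assumptions on $E$, we have $|\sigma_j|\leq\log(3\Lambda)$, and we can choose $j_0$ such that $|b_j|\leq\delta$ for all $j\geq j_0$. The maps $A_{N_j}$ and $B_j$ are homotopic to constants. So $u_j=e^{i\phi_j}$ with a real $C^2$ function $\phi_j$ on $\Omega$.

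When $j$ is fixed we drop it, and we mark quantities of level $j+1$ by a prime. Introduce
\[
 \tau_n=\prod_{i<n}\bar u^2\circ T^{iN},\qquad G_n=\tau_n\cdot(b\circ T^{nN}),\qquad\Sigma_n=\sum_{i<n}G_i,
\]
where $i$ starts at $0$. For $0\leq n<M$, introduce the weights
\[
 \theta_n=\frac{e^{\sigma\circ T^{nN}}}{\sum_{i<M}e^{\sigma\circ T^{iN}}}\leq\frac{C_0}M .
\]

The symbol $\cO$ stands for a smooth function, depending only on $M$, of finitely many of the $g\circ T^{nN}$, which vanishes to second order when all their $b$-components vanish. Its first derivatives with respect to all its arguments are thus bounded by $C_M\delta$. Using a cutoff, we regard it as defined for $u$ in the unit disc.

\begin{lemma}\label{lem:step}
 With remainders that involve only $0\leq n<2M$, we have
 \begin{align}
  Y&=\sum_{n<M}\theta_n\Sigma_n+\cO, &
  b'&=\Sigma_M+\tau_M\,(Y\circ T^{MN})-Y+\cO,\label{eq:rec1}\\
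  u'&=e^{i\cO}\prod_{n<M}u\circ T^{nN}, &
  \sigma'&=\log\Big(\frac1M\sum_{n<M}e^{\sigma\circ T^{nN}}\Big)+\cO .\label{eq:rec2}
 \end{align}
 In particular, $b'=\sum_{n<2M}w_nG_n+\cO$, where $w_n\in[0,1]$ are smooth functions of the $\sigma\circ T^{iN}$.
\end{lemma}

\begin{proof}
 Let $\hat A_n=(B\circ T^{nN})^{-1}A_{nN}B$. Multiply out \eqref{eq:block} and move the rotations to the left. This gives $\hat A_n=R_n(I+\Sigma_n+\cO)$, where $R_n=R(\prod_{i<n}u\circ T^{iN})$. By \eqref{eq:Qadd},
 \[
  \rho_{MN}e^{2Y}=N\sum_{n<M}e^{\sigma\circ T^{nN}}\hat A_n^\top\hat A_n=N\sum_{n<M}e^{\sigma\circ T^{nN}}(I+2\Sigma_n+\cO).
 \]
 As $\Sigma_n$ is traceless, we obtain the formulas for $Y$ and $\sigma'$. Those for $u'$ and $b'$ follow from $R(u')e^{b'}=e^{Y\circ T^{MN}}\hat A_Me^{-Y}$. The last claim follows from
 \[
  b'=\sum_{n<M}(\theta_n\circ T^{MN})\Sigma_{M+n}-\sum_{n<M}\theta_n\Sigma_n+\cO .\qedhere
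 \]
\end{proof}

The quantity we follow across the scales is $X_j=[b_j]_x^2$. It cannot grow much faster than $\sqrt{N_j}$.

\begin{lemma}\label{lem:apriori}
 We have $X_j\leq C_*(C_0M)^{j/2}$.
\end{lemma}

\begin{proof}
 Let $\Gamma_j=\|\nabla_{N_j}g_j\|_2^2$. A remainder satisfies $\|\nabla_{MN}\cO\|_2^2\leq C_M\delta^2\Gamma$.

 Write $w_nG_n=h_n\circ T^{nN}$, where $h_n=((w_n\tau_n)\circ T^{-nN})\,b$. Since $|b|\leq\delta$, we have $\|\nabla_Nh_n\|_2\leq(1+C_M\delta)\Gamma^{1/2}$. Lemma~\ref{lem:birk} gives $\|\nabla_{MN}b'\|_2^2\leq C_0M\Gamma$.

 The same bound holds for $u'$, because $\phi'=\sum_{n<M}\phi\circ T^{nN}+\cO$ up to a constant. It holds for $\sigma'$ because $\theta_n\leq C_0/M$. So $\Gamma_{j+1}\leq C_0M\Gamma_j$, and we conclude with $X_j\leq\|b_j\|_2\|\partial_xb_j\|_2$.
\end{proof}

Next we show that the $X_i$ with $i\leq j$ control all the other quantities. This is where the Toeplitz determinants enter.

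\begin{lemma}\label{lem:control}
 There are $\Theta=\Theta(\Lambda)\geq8$ and a constant $\cX_*>0$ such that
 \[
  \cX_j=\max\Big(\cX_*\Theta^j,\ \max_{j_0\leq i\leq j}\Theta^{j-i}X_i\Big)
 \]
 satisfies $[g_j]_{N_j}^2+S_{N_j}(g_j)\leq C_M\cX_j$ for all $j\geq j_0$.
\end{lemma}

\begin{proof}
 Put $\mathfrak m_j=[g_j]_{N_j}^2$ and $\mathfrak s_j=S_{N_j}(g_j)$. We claim that
 \begin{align}
  \mathfrak s_{j+1}&\leq C_0\mathfrak s_j+C_M\mathfrak m_j,\label{eq:c1}\\
  [\sigma_{j+1}]_{N_{j+1}}^2&\leq C_0[\sigma_j]_{N_j}^2+C_M\delta\,\mathfrak m_j,\label{eq:c2}\\
  [b_j]_{N_j}^2&\leq33X_j+2\delta\,\mathfrak s_j,\label{eq:c3}\\
  [u_j]_{N_j}^2&\leq C_M\sum_{i=j_0}^j4^{j-i}\big([b_i]_{N_i}^2+\delta\,\mathfrak m_i\big)+C_*4^j.\label{eq:c4}
 \end{align}
 By Lemma~\ref{lem:step}, $g'$ is a function of $2M$ translates of $g$. Its first partial derivatives are bounded by $C_0$, and its second derivatives by $C_M$. So \eqref{eq:c1} follows from parts (2) and (3) of Lemma~\ref{lem:S}. The main term of $\sigma'$ has partial derivatives at most $C_0/M$, which gives \eqref{eq:c2}. Part (1) of Lemma~\ref{lem:S} gives \eqref{eq:c3}.

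 For \eqref{eq:c4}, write
 \[
  A_{N_j}=\big(B_{j_0}e^{-Y_{j_0}}\cdots e^{-Y_{j-1}}\big)\circ T^{N_j}\cdot R(u_j)\cdot e^{b_j}e^{Y_{j-1}}\cdots e^{Y_{j_0}}B_{j_0}^{-1}.
 \]
 By \eqref{eq:rec1}, $|Y_i|\leq C_M\delta\leq1/8$ and $[Y_i]_{N_i}^2\leq C_M([b_i]_{N_i}^2+\delta\,\mathfrak m_i)$. So Lemma~\ref{lem:upper} applies along every loop in the $x$ or $y$ direction. Integrate it over $\omega$. By Proposition~\ref{prop:herman}, the left side is then non-negative. Add the resulting bound for $[u_j]_x^2$ to $N_j^{-1}$ times the bound for $[u_j]_y^2$. This gives \eqref{eq:c4}, because $[h]_{N_j}^2$ and $[h\circ T^{N_j}]_{N_j}^2$ are at most $2[h]_{N_i}^2$ for $i\leq j$.

 Let $\Theta\geq8$ be at least twice the constants $C_0$ in \eqref{eq:c1} and \eqref{eq:c2}. For a sequence $a_j$, write $a_j^*=\max_{j_0\leq i\leq j}\Theta^{j-i}a_i$. Iterating \eqref{eq:c1} gives $\mathfrak s_j^*\leq C_M\mathfrak m_j^*+C_*\Theta^j$. Insert this in \eqref{eq:c3}, insert the result in \eqref{eq:c4}, and iterate \eqref{eq:c2}. We obtain
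 \[
  \mathfrak m_j^*\leq C_MX_j^*+C_M\delta\,\mathfrak m_j^*+C_*\Theta^j .
 \]
 For small $\delta$ the middle term can be absorbed. Now take $\cX_*$ large.
\end{proof}

It follows that the terms of $\Sigma_n$ are almost orthogonal once they are a fixed distance apart.

\begin{lemma}\label{lem:white}
 There are real numbers $a_j$ such that at level $j$,
 \[
  \big|[\Sigma_n]_x^2-na_j\big|\leq C_0\cX_j\qquad(0\leq n\leq M^2).
 \]
\end{lemma}

\begin{proof}
 Let $\langle\cdot,\cdot\rangle$ be the real inner product belonging to $[\cdot]_x$, and put $c(d)=\langle G_0,G_d\rangle$. All indices below lie in $[0,M^2]$. By Lemma~\ref{lem:control}, $[\tau_n]_N^2\leq C_M\cX$. Since $G_{n+d}=\tau_n\cdot(G_d\circ T^{nN})$, \eqref{eq:unimod} and polarization give
 \[
  |\langle G_n,G_{n+d}\rangle-c(d)|\leq C_M\delta\cX,\qquad|c(d)|\leq(1+C_M\delta)\cX .
 \]

 Write $G_d=\tilde b\circ T^{dN}$, where $\tilde b=(\tau_d\circ T^{-dN})\,b$. Lemmas~\ref{lem:S} and \ref{lem:control} give $D_N(b)\leq C_M\delta\cX$. By \eqref{eq:defD} and \eqref{eq:unimod}, also $D_N(\tilde b)\leq C_M\delta\cX$.

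 If $d\geq66$, every frequency satisfies $|l|\geq33N|k|$ or $|l-dNk|\geq33N|k|$. In the first case $|k|\leq|l|/N-32|k|$, and in the second the same holds with $l-dNk$ in place of $l$. So by Cauchy--Schwarz,
 \[
  |c(d)|\leq D_N(b)^{1/2}[G_d]_x+[b]_xD_N(\tilde b)^{1/2}\leq C_M\delta^{1/2}\cX\qquad(d\geq66).
 \]
 Expand $[\Sigma_n]_x^2$. The claim follows with $a_j=\sum_{|d|<66}c(|d|)$.
\end{proof}

\section{Inductive use of the multiscale step}\label{sec:induction}

We now show that $\cX_j$ grows either almost like $N_j$ or very slowly. The first alternative will be excluded by Lemma~\ref{lem:apriori}. Write $a_j^+=\max(a_j,0)$.

\begin{lemma}\label{lem:two}
 There is $C_1=C_1(\Lambda)$ such that
 \be\label{eq:two}
 \begin{split}
  \cX_{j+1}&\leq C_1(Ma_j^++\cX_j),\\
  Ma_{j+1}&\geq\tfrac12M^2a_j-C_1(Ma_j^++\cX_j).
 \end{split}
 \ee
\end{lemma}

\begin{proof}
 By Lemma~\ref{lem:control}, a remainder satisfies $[\cO]_x^2\leq C_M\delta^2\cX_j$. Also $|\Sigma_n|$ and $|Y|$ are at most $C_M\delta$, and $\theta_n\leq C_0/M$. So \eqref{eq:rec1}, the product rule and Lemma~\ref{lem:white} show that
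 \[
  [Y]_x^2,\quad[\tau_n\,(Y\circ T^{nN})]_x^2\ \ (n\leq M^2),\quad X_{j+1}
 \]
 are all at most $C_0(Ma_j^++\cX_j)$. As $\cX_{j+1}=\max(\Theta\cX_j,X_{j+1})$, the first inequality follows.

 By \eqref{eq:rec2}, $\tau'_n=\tau_{nM}+\cO$. So summing the formula for $b'$ telescopes, and gives
 \[
  \Sigma'_M=\Sigma_{M^2}+\tau_{M^2}\,(Y\circ T^{M^2N})-Y+\cO .
 \]
 Hence $[\Sigma'_M]_x^2\geq\frac12[\Sigma_{M^2}]_x^2-C_0(Ma_j^++\cX_j)$. Apply Lemma~\ref{lem:white} at the levels $j$ and $j+1$, and use the first inequality.
\end{proof}

\begin{lemma}\label{lem:small}
 If $M$ is large enough in terms of $\Lambda$, then $\cX_j\leq C_*N_j^{1/8}$.
\end{lemma}

\begin{proof}
 Suppose that $Ma_j\geq\cX_j$ for some $j$. For $M\geq8C_1$, \eqref{eq:two} gives
 \[
  a_{j+1}\geq\big(\tfrac M2-2C_1\big)a_j\geq\tfrac M4a_j,\qquad\cX_{j+1}\leq2C_1Ma_j\leq8C_1a_{j+1}\leq Ma_{j+1}.
 \]
 So the supposition holds at all later scales, and $a_j$ grows at least like $(M/4)^j$. But Lemma~\ref{lem:white} with $n=1$ and Lemma~\ref{lem:apriori} give
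 \[
  a_j\leq C_0\cX_j\leq C_*\max\big(\Theta,\sqrt{C_0M}\big)^j .
 \]
 For large $M$ this is a contradiction. Thus $Ma_j<\cX_j$ for all $j$, and \eqref{eq:two} yields $\cX_{j+1}\leq2C_1\cX_j$. It remains to require $M\geq(2C_1)^8$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:phase}]
 Let $N=N_j$. By \eqref{eq:defp}, $\overline{p_N(E,\omega)}$ is the vector $A_N^\top e_1$, viewed as a complex number. By \eqref{eq:block}, $A_N^\top$ is a product of the rotation by $-\phi_j$ and at most $2j+3$ positive matrices of determinant one and norm at most $C_*$. A positive matrix turns every vector by less than $\pi/2$. So the continuous function $\log p_N(E,\cdot)-i\phi_j$ on $\Omega$ stays within $C_*j$ of a constant.

 For a real loop $\phi$ and $u=e^{i\phi}$, the identity $d\phi=-i\bar u\,du$ gives
 \[
  |k_0\hat\phi(k_0)|=\Big|\sum_kk\,\hat u(k)\overline{\hat u(k-k_0)}\Big|\leq[u]^2+|k_0| .
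 \]
 Apply this along the loops in the $x$ direction and integrate over $\omega$. We obtain $\|\Phi_N(E,\cdot)\|_1\leq C_*j+1+[u_j]_x^2$. Lemmas~\ref{lem:control} and \ref{lem:small} finish the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Let $R_0=\|f\|_\infty+4$. For $|z|\geq R_0$ and $n\geq1$ we have $|r_n-z|\leq R_0-3$. In the definition of $\Phi_N$ we may therefore replace $\log r_n$ by $\log(r_n/z)$ there. This continues $\Phi_N$ analytically to the connected open set $\mathcal U=\C_+\cup\{|z|>R_0\}$, and
\be\label{eq:laurent}
 \Phi_N(z,\omega)=-\frac{\hat f(k_0)}z\,\mathcal S_N(\omega)+O(z^{-2}),\qquad\mathcal S_N=\sum_{n=1}^Ne(k_0x_n),
\ee
as $z\to\infty$.

\begin{lemma}\label{lem:Phi}
 We have $|\Phi_N|\leq CN$ on the closed upper half-plane. Moreover, $\|\Phi_N(z,\cdot)\|_1\leq C\sqrt N$ uniformly on compact subsets of $\mathcal U$.
\end{lemma}

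\begin{proof}
 The first bound is clear for $|z|\geq R_0$. For the other $z=t+i\eta$, we have $0<\im\log p_N<\pi N$ and $|p_N|\leq C^N$. All zeros of $p_N$ lie in the lower half-plane, so $|p_N(z)|\geq|p_N(t)|\geq\|A_N(t)\|^{-1}\geq C^{-N}$. This proves the first bound.

 The derivative of $r_n$ with respect to the value $f(x_{n-i})$ is $-(r_{n-i}\cdots r_{n-1})^{-2}$. It decays exponentially in $i$, uniformly on compact subsets of $\mathcal U$. Indeed, $|r_n|\geq3$ for $|z|>R_0$. On compact subsets of $\C_+$, the $r_n$ stay in a compact subset of $\C_+$, and
 \[
  |r_n|^{-2}=\frac{\im r_{n+1}}{\im r_n}\Big(1-\frac{\im z}{\im r_{n+1}}\Big).
 \]
 Hence $\|\nabla_1(\log r_n\circ T^{-n})\|_\infty\leq C$. Lemma~\ref{lem:birk} gives $\|\partial_x\log p_N\|_2\leq C\sqrt N$, which implies the second bound.
\end{proof}

\begin{lemma}\label{lem:weyl}
 For every integer $M\geq2$ and every $\eps>0$, there are infinitely many $N=M^j$ with $\|\mathcal S_N\|_1\geq N^{1/2-\eps}$.
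\end{lemma}

\begin{proof}
 Integrating over $y$ gives $\|\mathcal S_N\|_2^2=N$. If $K\geq3$, integrating over $y$ and $\omega_{K-2}$ gives $\|\mathcal S_N\|_4^4\leq2N^2$, since two integers are determined up to order by their sum and the sum of their squares. H\"older's inequality then yields $\|\mathcal S_N\|_1\geq\sqrt{N/2}$.

 If $K=2$, let $q$ be the denominator of a convergent of $k_0\alpha/2$, and choose $N=M^j\in[q,Mq)$. Weyl's inequality \cite[Lemma~2.4]{vau} gives
 \[
  \|\mathcal S_N\|_\infty\leq C_\eps N^{1+\eps/2}\big(q^{-1}+N^{-1}+qN^{-2}\big)^{1/2}\leq CN^{1/2+\eps/2}.
 \]
 Now use $\|\mathcal S_N\|_1\geq\|\mathcal S_N\|_2^2/\|\mathcal S_N\|_\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
 Suppose that $|\cZ|>0$. By Proposition~\ref{prop:kotani}, there are $\Lambda$ and a set $\cZ_1\subseteq\cZ$ of positive measure on which Proposition~\ref{prop:phase} applies. Let $M$ be the integer it provides. The functions
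 \[
  \varphi_j(z)=\frac{\log\|\Phi_{M^j}(z,\cdot)\|_1}{\log M^j}
 \]
 are subharmonic on $\mathcal U$, because $\Phi_N$ is analytic in $z$. Let $\varphi$ be the upper semicontinuous regularization of $\limsup\varphi_j$. By Lemma~\ref{lem:Phi}, $\varphi$ is subharmonic or identically $-\infty$, and $\varphi\leq1/2$ on $\mathcal U$.

 On the closed upper half-plane, $\varphi_j\leq1+o(1)$ uniformly. On $\cZ_1$, $\limsup\varphi_j\leq1/8$. The Poisson inequality and Fatou's lemma give $\varphi\leq1-\frac78h_1$ on $\C_+$, where $h_1$ is the harmonic measure of $\cZ_1$. So $\varphi<1/2$ at some points above a density point of $\cZ_1$. By the maximum principle, $\varphi<1/2$ on all of $\mathcal U$.

 By Hartogs' lemma, there is $c>0$ such that $\varphi_j\leq1/2-c$ on the circle $|z|=2R_0$ for all large $j$. Cauchy's formula and \eqref{eq:laurent} now give $\|\mathcal S_N\|_1\leq CN^{1/2-c}$ for all $N=M^j$. This contradicts Lemma~\ref{lem:weyl}. Hence $|\cZ|=0$.
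\end{proof}

\end{document}
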